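\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs,hyperref}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\title{Collapse of commutators\\ in noncommutative $L_1$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the number of scales at which a Lipschitz map from a nilpotent group to a noncommutative $L_1$ space fails to collapse commutators. Consequently the ball of radius $n$ in the discrete Heisenberg group, or in any group of polynomial growth that is not virtually abelian, incurs distortion at least a universal power of $\log n$ in the trace class. For $L_1$ itself we obtain the exponent $\frac14-o(1)$ for all of these groups, and $\frac14$ cannot be improved.
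\end{abstract}

\section{Introduction}

Fix an integer $s\ge 2$. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $s$ on two generators $e_1,e_2$, and let $G$ be the corresponding simply connected Lie group. For $s=2$ this is the Heisenberg group. We identify the span of $e_1,e_2$ with the Euclidean plane $\R^2$ and give $G$ the associated left-invariant Carnot--Carath\'eodory metric $d$. Write $|g|=d(1,g)$, $B_r=\{g:|g|\le r\}$ and $Z=[e_1,e_2]$. For a Banach space $E$, a Lipschitz map $f:G\to E$ and $r\in(0,1]$, put
$$
v_f(r)=\frac{1}{\vol(B_1)}\int_{B_1}\frac{\|f(xe^{r^2Z})-f(x)\|}{r}\,dx .
$$
For $\e>0$ define the {\bf modulus of collapse} by
\begin{equation}\label{eq:def L}
\LL^{s\to E}(\e)=\sup\left\{\int_0^1\mathbf 1_{\{v_f(r)>\e\}}\frac{dr}{r}:\ f:G\to E\text{ is $1$-Lipschitz}\right\}.
\end{equation}

The points $x$ and $xe^{r^2Z}$ are at distance $r|e^Z|$. So $\LL^{s\to E}(\e)$ counts the scales at which a Lipschitz map can avoid contracting this distance by a factor of about $\e$. As explained in Section~\ref{sec:groups}, an upper bound on it gives a lower bound on the distortion in $E$ of balls in nonabelian nilpotent groups of step $s$.

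Semmes~\cite{Sem} deduced from Pansu's differentiation theorem~\cite{Pan} that the Heisenberg group has no bi-Lipschitz embedding into $\R^n$. This extends to targets with the Radon--Nikod\'ym property~\cite{CK06,LeN}. For uniformly convex targets there are quantitative results, both for the Heisenberg group~\cite{ANT,LaN} and for general nilpotent groups~\cite{Li,Ryo}.

The target $L_1$ lies outside these theories. Cheeger and Kleiner~\cite{CK10} proved that it does not contain the Heisenberg group. Cheeger, Kleiner and Naor~\cite{CKN} showed that the ball of radius $n$ in the discrete Heisenberg group has $L_1$ distortion at least a power of $\log n$. Naor and Young found the exact order, which is $\sqrt{\log n}$ in dimensions $5$ and higher~\cite{NY18} and $\sqrt[4]{\log n}$ in dimension $3$~\cite{NY22}. For arbitrary nonabelian Carnot groups, nonembeddability into $L_1$ is due to Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi-Golo~\cite{EGLNN}. Their proof uses iterated blow-ups and gives no rate.

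These proofs express an $L_1$ metric as a superposition of cuts and then study sets of finite perimeter. No such representation is available for the trace class $S_1$, the space of operators on $\ell_2$ with norm $\mathrm{tr}\sqrt{A^*A}$. Although $S_1$ has the Radon--Nikod\'ym property, this does not help with discrete groups. Embeddings of larger and larger balls produce in the limit a map into an ultrapower of $S_1$, and that space contains $L_1$. To our knowledge, it has remained open whether the balls of the discrete Heisenberg group embed into $S_1$ with bounded distortion. We are also not aware of any rate in $L_1$ that is valid for all nilpotent groups.

The following theorem answers both questions. A \emph{noncommutative $L_1$ space} is the predual $\M_*$ of a von Neumann algebra $\M$. Examples are $L_1$, $S_1$, and the dual of any $C^*$-algebra. The notation $\lesssim$ hides a constant factor, which may depend on the parameters shown as subscripts.

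\begin{theorem}\label{thm:main}
There is a universal constant $q<\infty$ such that for all $s\ge2$ and $\e\in(0,\frac12)$,
\begin{equation}\label{eq:main}
\LL^{s\to E}(\e)\lesssim_s
\begin{cases}
\e^{-4}\log(1/\e)&\text{if } E=L_1(\mu),\\
\e^{-q}&\text{if $E$ is a noncommutative $L_1$ space}.
\end{cases}
\end{equation}
\end{theorem}

The embedding of~\cite{NY22}, combined with~\eqref{eq:transfer} below, shows that $\LL^{s\to L_1}(\e)\gtrsim_s\e^{-4}$ for small $\e$. So the first estimate in~\eqref{eq:main} is sharp up to the logarithm. For $s=2$ that estimate is not new, since~\cite{NY22} contains an endpoint inequality with exponent $4$. The second estimate appears to be new already for $s=2$ and $E=S_1$. Our proof allows $q=2^{15}$, and we do not determine the best exponent.

\begin{question}
Is $\LL^{2\to S_1}(\e)=\e^{-4+o(1)}$ as $\e\to0$?
\end{question}

\subsection{Groups of polynomial growth}\label{sec:groups}
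Let $\Gamma$ be a finitely generated group with a word metric $d_\Gamma$, and let $\Gamma_n$ be the ball of radius $n$ about the identity. Denote by $c_E(\Gamma_n)$ the infimum of those $D\ge1$ for which some $\varphi:\Gamma_n\to E$ satisfies
\begin{equation}\label{eq:distortion}
\forall\,x,y\in\Gamma_n,\qquad \frac{d_\Gamma(x,y)}{D}\le\|\varphi(x)-\varphi(y)\|\le d_\Gamma(x,y).
\end{equation}

\begin{theorem}\label{thm:groups}
Suppose that $\Gamma$ has polynomial growth and is not virtually abelian. Then for every $n\ge3$ and every von Neumann algebra $\M$,
$$
c_{\M_*}(\Gamma_n)\gtrsim_\Gamma(\log n)^{1/q}
\qquad\text{and}\qquad
c_{L_1}(\Gamma_n)\gtrsim_\Gamma\left(\frac{\log n}{\log\log n}\right)^{1/4}.
$$
\end{theorem}

Virtually abelian groups embed bi-Lipschitzly into Euclidean space, and $c_{\ell_2}(\Gamma_n)\lesssim_\Gamma\sqrt{\log n}$ for every group of polynomial growth~\cite{Ass}. Hence for such groups $c_{S_1}(\Gamma_n)$ is either bounded or lies between two universal powers of $\log n$. The Heisenberg group is doubling and has an equivalent metric of negative type~\cite{LeN}. So there are uniformly doubling $n$-point metrics of negative type whose distortion in $S_1$ is $\gtrsim(\log n)^{1/q}$.

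We now deduce Theorem~\ref{thm:groups} from Theorem~\ref{thm:main}. In this deduction $c,C>0$ and the implied constants depend only on $(\Gamma,d_\Gamma)$, and they may change from line to line.

By Gromov's theorem~\cite{Gro}, $\Gamma$ has a torsion-free nilpotent subgroup $\Lambda$ of finite index. By Malcev's theorem~\cite[Ch.~II]{Rag}, $\Lambda$ is a cocompact lattice in a simply connected nilpotent Lie group $N$. The group $N$ is nonabelian; let $s$ be at least its step. Fix a left-invariant Riemannian metric $d_N$ on $N$. The restrictions of $d_N$ and $d_\Gamma$ to $\Lambda$ are bi-Lipschitz equivalent.

Choose $X,Y$ in the Lie algebra $\mathfrak n$ of $N$ with $[X,Y]\notin[\mathfrak n,[\mathfrak n,\mathfrak n]]$. The assignment $e_1\mapsto X$, $e_2\mapsto Y$ defines a Lipschitz homomorphism $\pi:G\to N$. In the largest step two quotient of $N$, a curve of length $l$ that starts at the identity ends at a point whose exponential coordinates are $O(l+l^2)$. Therefore
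\begin{equation}\label{eq:undistorted}
\forall\, r\ge1,\qquad d_N\big(1,\pi(e^{r^2Z})\big)=d_N\big(1,e^{r^2[X,Y]}\big)\gtrsim r .
\end{equation}

Let $\varphi$ satisfy~\eqref{eq:distortion}. We may assume that $\varphi(1)=0$, that $n$ is large, and that $D\le\sqrt n$. Multiply $\varphi(x)$ by $\min\{1,2-2d_\Gamma(1,x)/n\}$ and extend by zero. This gives a $3$-Lipschitz map $\widetilde\varphi:\Gamma\to E$ that agrees with $\varphi$ on the ball of radius $n/2$. Take a compactly supported Lipschitz function $\psi\ge0$ on $N$ with $\sum_{\gamma\in\Lambda}\psi(\gamma^{-1}x)=1$ for all $x$, and set
$$
F(x)=\sum_{\gamma\in\Lambda}\psi(\gamma^{-1}x)\widetilde\varphi(\gamma).
$$
Then $F$ is $C$-Lipschitz, and $\|F(x)-\widetilde\varphi(\gamma)\|\lesssim1+d_N(x,\gamma)$ for $\gamma\in\Lambda$. Comparing with the nearest lattice points, we get
\begin{equation}\label{eq:F lower}
\|F(x)-F(y)\|\ge\frac{c}{D}d_N(x,y)-C
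\end{equation}
for all $x,y\in N$ within distance $cn$ of the identity.

Let $\delta_t$ be the dilation of $G$ by the factor $t$, where $t$ is a sufficiently small constant multiple of $n$. The map $f=(Ct)^{-1}F\circ\pi\circ\delta_t$ is $1$-Lipschitz. By~\eqref{eq:undistorted} and~\eqref{eq:F lower} we have $v_f(r)\ge c/D-C/(nr)$ for $r\in[1/t,1]$. Since $D\le\sqrt n$, it follows that $v_f(r)\gtrsim 1/D$ for $r\in[C/\sqrt n,1]$. Thus
\begin{equation}\label{eq:transfer}
\LL^{s\to E}\left(\frac cD\right)\ge\frac12\log n-C .
\end{equation}
Inserting~\eqref{eq:main} into~\eqref{eq:transfer} proves Theorem~\ref{thm:groups}.

\begin{remark}
{\em Theorem~\ref{thm:main} also gives a vertical versus horizontal inequality, in the sense of~\cite{LaN,NY18}, on every simply connected nilpotent Lie group $N$ of step at most $s$. For left-invariant vector fields $X,Y$, every $\psi\in C_c^\infty(N)$ and every $p>4$,
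$$
\left(\int_0^\infty\left(\int_N\frac{|\psi(xe^{r^2[X,Y]})-\psi(x)|}{r}\,dx\right)^p\frac{dr}{r}\right)^{1/p}\lesssim_{s,p}\|X\psi\|_1+\|Y\psi\|_1 .
$$
Indeed, define $\pi$ as above and let $f(g)=\psi(\,\cdot\,\pi(g))\in L_1(N)$. The Lipschitz constant of $f$ is at most $\|X\psi\|_1+\|Y\psi\|_1$, and $v_f(r)$ equals the inner integral. Integrating~\eqref{eq:main} against $\e^{p-1}d\e$ bounds the contribution of $r\le1$. Now replace $X,Y$ by $tX,tY$ and let $t\to\infty$.}
\end{remark}

\section{Proof of Theorem~\ref{thm:main} when $E=L_1(\mu)$}\label{sec:commutative}

We follow the scheme that Li and Naor~\cite{LiN} use for affine approximation, which they trace to Enflo's midpoint argument and to~\cite{CKN}. One attaches to each scale an energy that is monotone and bounded, finds two consecutive scales with almost the same energy, and draws a rigidity conclusion from near equality in a convexity inequality. In~\cite{LiN} the target is uniformly convex, and the conclusion is that the map is almost affine. For our targets that conclusion is false~\cite{BJLPS}.

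What survives is that the map splits into pieces, each of which is almost constant in some horizontal direction. This is enough, because a commutator can be traced around a long thin rectangle whose long sides point in that direction. The corresponding qualitative mechanism is the rigidity of sets with constant horizontal normal~\cite{FSSC,AKL}. Area-preserving stretches, and the exponent $4$ to which they lead, are central in~\cite{NY22}. In this section we reduce Theorem~\ref{thm:main} to a statement about martingales and verify that statement for $L_1$. Section~\ref{sec:noncommutative} verifies it in general.

From now on implied constants may depend on $s$, and all Banach spaces are regarded as real. We use the following standard facts about $G$; see~\cite{LD} for background. Haar measure is bi-invariant, and $\vol(B_r)=r^Q\vol(B_1)$ for some $Q=Q(s)$. Since $B_Rw\subseteq B_{R+|w|}$, the total variation distance between the laws of $g$ and $gw$ satisfies
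\begin{equation}\label{eq:TV}
g\text{ uniform on }B_R\implies d_{\mathrm{TV}}(g,gw)\lesssim\frac{|w|}{R}.
\end{equation}
Next, for $\eta\in(0,1]$ and $\rho>0$,
\begin{equation}\label{eq:conjugation}
|g|\le\eta\rho\ \text{ and }\ |w|\le\rho\implies|w^{-1}gw|\lesssim\eta^{1/s}\rho .
\end{equation}
To see this, rescale so that $\rho=1$. Then $\log g$ has Euclidean norm $O(\eta)$, hence so does $\mathrm{Ad}_{w^{-1}}\log g$, and the ball-box estimate gives~\eqref{eq:conjugation}.

Finally, $G$ is generated by the one-parameter subgroups of $e_1$ and $e_2$. Fix real numbers $c_1,\ldots,c_{l_0}$ and indices $\iota_1,\ldots,\iota_{l_0}\in\{1,2\}$ with $e^Z=\prod_{l=1}^{l_0}\exp(c_le_{\iota_l})$, and put $\lambda=1+\sum_l|c_l|$. Since $\mathfrak g$ is free, every invertible linear map $S$ of $\R^2$ extends to an automorphism, which sends $Z$ to $(\det S)Z$. Hence
\begin{equation}\label{eq:rectangle}
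\forall\,S\in SL_2(\R),\ \forall\,r>0,\qquad e^{r^2Z}=\prod_{l=1}^{l_0}\exp\left(rc_lSe_{\iota_l}\right).
\end{equation}

For smooth $f:G\to E$ define $Df(x)\in\Hom(\R^2,E)$ by $Df(x)W=\frac{d}{dt}\big|_{t=0}f(xe^{tW})$. If $f$ is $1$-Lipschitz then $\|Df(x)W\|\le|W|$. The first lemma says that an increment of $f$ is determined, up to a small error, by averages of $Df$ at a much finer scale.

\begin{lemma}\label{lem:increment}
Let $f:G\to E$ be smooth and $1$-Lipschitz, let $\rho>0$ and let $\eta\in(0,1]$. Suppose that $h$ is a random element of $G$ with $|h|\le\eta^{s(s+1)}\rho$, and put $\Phi(x)=\E[Df(xh)]$. Then for every $W\in\R^2$ with $|W|\le\rho$ there is a random element $w$ of $B_{2\rho}$ such that
$$
\forall\,y\in G,\qquad\big\|f(ye^W)-f(y)-\E[\Phi(yw)W]\big\|\lesssim\eta\rho .
$$
\end{lemma}

\begin{proof}
Let $g$ be uniform on $B_{\eta^s\rho}$ and let $t$ be uniform on $[0,1]$, with $g,t,h$ independent. Set $w=ge^{tW}$. We have $d(yg,y)\le\eta\rho$, and $d(yge^W,ye^W)\lesssim\eta\rho$ by~\eqref{eq:conjugation}. So $f(ye^W)-f(y)$ is within $O(\eta\rho)$ of
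$$
\E\big[f(yge^W)-f(yg)\big]=\E[Df(yw)W].
$$
Write $wh=gh'e^{tW}$, where $h'=e^{tW}he^{-tW}$. By~\eqref{eq:conjugation} we have $|h'|\lesssim\eta^{s+1}\rho$. Conditioning on $t,h$ and using~\eqref{eq:TV}, we get $d_{\mathrm{TV}}(w,wh)\lesssim\eta$. Therefore $\E[Df(yw)W]$ is within $O(\eta\rho)$ of $\E[Df(ywh)W]=\E[\Phi(yw)W]$.
\end{proof}

For $u\in\Hom(\R^2,E)$ write
$$
\tn{u}=\|ue_1\|+\|ue_2\|,
$$
so that $\|uW\|\le|W|\cdot\tn u$. Fix a filtration $(\F_j)$. Call a random variable \emph{$\F_a$-simple} if it takes finitely many values, each on an event of $\F_a$. A \emph{splitting of size $H$ at time $a$} is a family of at most $H$ pairs $(T_i,S_i)$ with the following properties.
\begin{itemize}
\item Each $T_i$ is an $\F_a$-simple linear operator on $E$ of norm at most $1$, and $\sum_iT_i=\mathrm{Id}_E$.
\item Each $S_i$ is a nonrandom element of $SL_2(\R)$ of operator norm at most $H$.
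\end{itemize}
Martingales will always be Bochner integrable and take values in $\Hom(\R^2,E)$.

\begin{lemma}\label{lem:reduction}
Fix $m\in\N$, $H\ge1$ and $\e\in(0,\frac12]$. Suppose that for every martingale $(u_j)_{j=0}^m$ with $\tn{u_j}\le2$ there exist $a\in\{0,\ldots,m-1\}$ and a splitting of size $H$ at time $a$ such that
\begin{equation}\label{eq:good splitting}
\sum_i\E\tn{T_iu_{a+1}S_i}\le\e .
\end{equation}
Then $\LL^{s\to E}(C_s\e)\lesssim m\log(H/\e)$, where $C_s$ depends only on $s$.
\end{lemma}

\begin{proof}
Put $\eta=\e/H^2$, $\kappa=s(s+1)$ and $K=2\lambda H\eta^{-\kappa-1}$. Let $f:G\to E$ be $1$-Lipschitz. We claim that for all positive $r_1,\ldots,r_m$ with $r_1\le1/K$ and $r_{j+1}\le r_j/K$,
\begin{equation}\label{eq:one good scale}
\min_{1\le j\le m}v_f(r_j)\le C_s\e .
\end{equation}
Granting this, consider the set of $r\in(0,1/K]$ with $v_f(r)>C_s\e$. A maximal subset of it whose logarithms are $(\log K)$-separated has fewer than $m$ elements. So the integral in~\eqref{eq:def L} is at most $(2m-1)\log K\lesssim m\log(H/\e)$, as required.

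In proving~\eqref{eq:one good scale} we may assume that $f$ is smooth. Indeed, if $\psi$ runs through a smooth approximate identity, then the maps $x\mapsto\int\psi(g)f(gx)\,dg$ are smooth and $1$-Lipschitz, and they converge to $f$ locally uniformly.

Set $\rho_j=\lambda Hr_j$ and $R_j=\rho_j/\eta$. The choice of $K$ ensures that
\begin{equation}\label{eq:tails}
\sum_{j=1}^mR_j\le\eta\qquad\text{and}\qquad\sum_{j=b+1}^mR_j\le\eta^\kappa\rho_b\quad\text{for }1\le b\le m.
\end{equation}
Let $g_0,\ldots,g_m$ be independent, with $g_0$ uniform on $B_1$ and $g_j$ uniform on $B_{R_j}$ for $j\ge1$. Define
$$
x_j=g_0g_1\cdots g_j,\qquad\F_j=\sigma(g_0,\ldots,g_j),\qquad u_j=\E[Df(x_m)\,|\,\F_j].
$$
Then $\tn{u_j}\le2$, so we can choose $a$ and $(T_i,S_i)$ satisfying~\eqref{eq:good splitting}. Write $b=a+1$, $r=r_b$, $\rho=\rho_b$ and $h=g_{b+1}\cdots g_m$. By~\eqref{eq:tails}, Lemma~\ref{lem:increment} applies to $h$. The resulting function $\Phi$ satisfies $u_b=\Phi(x_b)$.

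Fix $i$, and put $W_l=rc_lS_ie_{\iota_l}$ and $y_l=e^{W_1}\cdots e^{W_{l-1}}$. Note that $\sum_l|W_l|\le\rho$. Let $w$ be the random element that Lemma~\ref{lem:increment} assigns to $W_l$, taken independent of $\F_m$. Since $T_i$ is a contraction,
$$
\E\big\|T_i\big(f(x_by_le^{W_l})-f(x_by_l)\big)\big\|\le\E\|T_i\Phi(x_ag_by_lw)W_l\|+O(\eta\rho).
$$
Condition on $\F_a$ and $w$. This fixes $T_i$ and $x_a$, while $g_b$ remains uniform on $B_{R_b}$. Since $|y_lw|\le3\rho=3\eta R_b$, by~\eqref{eq:TV} we may replace $g_by_lw$ by $g_b$ at a further cost of $O(\eta\rho)$. Thus
$$
\E\big\|T_i\big(f(x_by_le^{W_l})-f(x_by_l)\big)\big\|\le r|c_l|\,\E\tn{T_iu_bS_i}+O(\eta\rho).
$$
Sum over $l$ using~\eqref{eq:rectangle}, and then over $i$ using $\sum_iT_i=\mathrm{Id}_E$. The result is
$$
\E\big\|f(x_be^{r^2Z})-f(x_b)\big\|\le\lambda r\sum_i\E\tn{T_iu_bS_i}+O(H\eta\rho)\stackrel{\eqref{eq:good splitting}}{\lesssim}\e r .
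$$
The integrand on the left is at most $\lambda r$, and $d_{\mathrm{TV}}(x_b,g_0)\lesssim\eta$ by~\eqref{eq:TV} and~\eqref{eq:tails}. Hence $v_f(r)\lesssim\e$, which is~\eqref{eq:one good scale}.
\end{proof}

For $n\in\N$ we use the notation $V_i=(\cos(\pi i/n),\sin(\pi i/n))$, and we write $V^\perp$ for the counterclockwise rotation of $V$ by a right angle.

\begin{proof}[Proof of Theorem~\ref{thm:main} when $E=L_1(\mu)$]
Passing to real and imaginary parts, we may assume that the scalars are real. Fix a large $n\in\N$, put $m=n^2$, and let $(u_j)_{j=0}^m$ be a martingale with $\tn{u_j}\le2$. Regard $u_j$ as a random element of $L_1(\mu;\R^2)$. The energy
$$
\mathscr E_j=\E\int|u_j|\,d\mu
$$
is nondecreasing in $j$ and lies in $[0,2]$. So $\mathscr E_{a+1}-\mathscr E_a\le2/n^2$ for some $a<m$.

Choose an $\F_a$-simple $\widetilde u$ with $\E\int|u_a-\widetilde u|\,d\mu\le1/n^2$. At each point of the measure space let $\nu$ be the first of $V_0,\ldots,V_{2n-1}$ that maximizes $\langle\widetilde u,\nu\rangle$. Then $\langle\widetilde u,\nu\rangle\ge\cos(\frac{\pi}{2n})|\widetilde u|$, and $\nu$ is an $\F_a$-simple element of $L_\infty(\mu;\R^2)$. Writing $u=u_{a+1}$, the martingale property gives
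$$
\E\int\big(|u|-\langle u,\nu\rangle\big)\,d\mu=\mathscr E_{a+1}-\E\int\langle u_a,\nu\rangle\,d\mu\lesssim\frac1{n^2}.
$$
Since $\langle u,\nu^\perp\rangle^2=|u|^2-\langle u,\nu\rangle^2\le2|u|(|u|-\langle u,\nu\rangle)$, the Cauchy--Schwarz inequality yields
$$
\E\int|\langle u,\nu^\perp\rangle|\,d\mu\lesssim\frac1n .
$$

Let $T_i$ be multiplication by the indicator of $\{\nu=V_i\}$, and let $S_i$ be the matrix with columns $V_i/\sqrt n$ and $\sqrt nV_i^\perp$. This is a splitting of size $2n$ at time $a$, and
$$
\sum_i\E\tn{T_iuS_i}=\frac1{\sqrt n}\,\E\int|\langle u,\nu\rangle|\,d\mu+\sqrt n\,\E\int|\langle u,\nu^\perp\rangle|\,d\mu\lesssim\frac1{\sqrt n}.
$$
By Lemma~\ref{lem:reduction}, there is $C$ depending only on $s$ such that $\LL^{s\to E}(C/\sqrt n)\lesssim n^2\log n$ for all large $n$. As $\LL^{s\to E}$ is nonincreasing, this gives the first estimate in~\eqref{eq:main}.
\end{proof}

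\section{Proof of Theorem~\ref{thm:main} when $E=\M_*$}\label{sec:noncommutative}

Two noncommuting operators $ue_1,ue_2$ do not determine a field of directions, so the preceding splitting has no direct analogue. We can still cut according to the sign of a single operator $uV$. This leaves two diagonal blocks and an off-diagonal part, and we shall see that the norm is uniformly convex with respect to the off-diagonal part. Each cut alters the operators that have yet to be cut, so it needs its own choice of scales. To keep the bound polynomial, we make only a bounded number of cuts at a time. We then stretch every piece by an element of $SL_2(\R)$, which halves the total size, and start again.

The map $\varphi\mapsto(\operatorname{Re}\varphi,\operatorname{Im}\varphi)$ embeds $\M_*$ with distortion at most $2$ into the hermitian part of $(\M\oplus\M)_*$. We may therefore assume that $E$ is the space of hermitian normal functionals on a von Neumann algebra $\M$. A \emph{symmetry} is a self-adjoint $J\in\M$ with $J^2=1$. By the Jordan decomposition~\cite[Sec.~III.4]{Tak}, for every $\varphi\in E$ there is a symmetry $J$ with $\varphi(J)=\|\varphi\|$. For $S_1$ we have $\varphi=\mathrm{tr}(A\,\cdot)$ with $A$ self-adjoint, and $J$ is the sign of $A$. We measure the failure of positivity by
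$$
\Delta(\varphi)=\|\varphi\|-\varphi(1)\ge0 .
$$
The next lemma collects standard facts about compressions.

\begin{lemma}\label{lem:blocks}
Let $J$ be a symmetry and put $p_\pm=(1\pm J)/2$. Define operators on $E$ by $(P_\pm\varphi)(x)=\varphi(p_\pm xp_\pm)$ and $P_0=\mathrm{Id}_E-P_+-P_-$. Then every $\varphi\in E$ satisfies
\begin{align}
\|P_+\varphi\|+\|P_-\varphi\|&\le\|\varphi\|,\label{eq:pinch}\\
\Delta(P_+\varphi)+\Delta(P_-\varphi)&\le\Delta(\varphi),\label{eq:keep sign}\\
\Delta(P_+\varphi)+\Delta(-P_-\varphi)&\le\|\varphi\|-\varphi(J),\label{eq:get sign}\\
\varphi(J)^2+\|P_0\varphi\|^2&\le\|\varphi\|^2.\label{eq:convex}
\end{align}
\end{lemma}

\begin{proof}
If $x,y\in\M$ are contractions then so is $p_+xp_++p_-yp_-$. This gives~\eqref{eq:pinch}. Subtracting $\varphi(p_+)\pm\varphi(p_-)$ from both sides gives~\eqref{eq:keep sign} and~\eqref{eq:get sign}.

Let $x$ be a self-adjoint contraction. Then $(P_0\varphi)(x)=\varphi(y)$, where $y=(x-JxJ)/2$ is a self-adjoint contraction with $Jy=-yJ$. If $\alpha^2+\beta^2=1$ then $(\alpha J+\beta y)^2=\alpha^2+\beta^2y^2\le1$, so $\alpha\varphi(J)+\beta\varphi(y)\le\|\varphi\|$. Maximizing over $\alpha,\beta$ and $x$ proves~\eqref{eq:convex}.
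\end{proof}

For the rest of the paper fix
$$
n=576,\qquad\ell=(12n)^4,\qquad A=\ell^n .
$$
Intervals have integer endpoints, and the length of $[a,b]$ is $b-a$.

\begin{lemma}\label{lem:halving}
Let $\tau\in\N$, and let $\mathscr U$ be a finite family of martingales, for a common filtration, indexed by an interval $[a_0,b_0]$ of length $A\tau$. Then there is a subinterval $[a,b]$ of length $\tau$, and for each $u\in\mathscr U$ there is a splitting $(T_{u,i},S_{u,i})_i$ of size $A$ at time $a$, such that
$$
\sum_{u\in\mathscr U}\sum_i\E\tn{T_{u,i}u_bS_{u,i}}\le\frac12\sum_{u\in\mathscr U}\E\tn{u_{b_0}} .
$$
\end{lemma}

\begin{proof}
Put $U=\sum_u\E\tn{u_{b_0}}$. If $U=0$ then all the martingales vanish, so assume that $U>0$.

For $i=0,\ldots,n$ we construct nested intervals $[a_i,b_i]$ of length $\ell^{n-i}\tau$, together with $\F_{a_i}$-simple operators $D_{u,\sigma}$ indexed by $u\in\mathscr U$ and $\sigma=(\sigma_0,\ldots,\sigma_{i-1})\in\{+,-\}^i$. They will satisfy
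\begin{equation}\label{eq:total mass}
\forall\,\varphi\in E,\qquad\sum_{|\sigma|=i}\|D_{u,\sigma}\varphi\|\le\|\varphi\| ,
\end{equation}
where $|\sigma|$ is the length of the word $\sigma$. We start with $D_{u,\emptyset}=\mathrm{Id}_E$.

Suppose that stage $i<n$ has been reached. Each $(D_{u,\sigma}u_j)_{j\in[a_i,b_i]}$ with $|\sigma|=i$ is a martingale. Hence the energy
$$
\mathscr E(j)=\sum_u\sum_{|\sigma|=i}\E\|D_{u,\sigma}u_jV_i\|
$$
is nondecreasing on $[a_i,b_i]$. By~\eqref{eq:total mass} it is at most $U$. Divide $[a_i,b_i]$ into $\ell$ equal intervals, and let $[a_{i+1},b_{i+1}]$ be one on which $\mathscr E$ increases by at most $U/\ell$. Approximating by simple random variables, choose $\F_{a_{i+1}}$-simple symmetries $J_{u,\sigma}$ with
$$
\sum_u\sum_{|\sigma|=i}\E\big[(D_{u,\sigma}u_{a_{i+1}}V_i)(J_{u,\sigma})\big]\ge\mathscr E(a_{i+1})-\frac U\ell .
$$
By the martingale property, the left-hand side is unchanged if $u_{a_{i+1}}$ is replaced by a later $u_j$. So for every $j\in[a_{i+1},b_{i+1}]$,
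\begin{equation}\label{eq:defect}
\sum_u\sum_{|\sigma|=i}\E\Big[\|D_{u,\sigma}u_jV_i\|-(D_{u,\sigma}u_jV_i)(J_{u,\sigma})\Big]\le\frac{2U}\ell .
\end{equation}
With $P_+,P_-,P_0$ the operators associated to $J_{u,\sigma}$, define
$$
D_{u,\sigma+}=P_+D_{u,\sigma},\qquad D_{u,\sigma-}=P_-D_{u,\sigma},\qquad O_{u,\sigma}=P_0D_{u,\sigma}.
$$
By~\eqref{eq:pinch}, the estimate~\eqref{eq:total mass} holds at stage $i+1$. This completes the construction.

Let $[a,b]=[a_n,b_n]$, so that~\eqref{eq:defect} holds with $j=b$ for every $i<n$. For each $u$ we have
\begin{equation}\label{eq:decomposition}
\mathrm{Id}_E=\sum_{|\sigma|<n}O_{u,\sigma}+\sum_{|\sigma|=n}D_{u,\sigma}.
\end{equation}
There are fewer than $2^{n+1}\le A$ terms, and all of them are $\F_a$-simple contractions. It remains to pair each term with a matrix.

Consider first the operators $O_{u,\sigma}$ with $|\sigma|=i$. By~\eqref{eq:convex} we have $\|P_0\varphi\|^2\le2\|\varphi\|(\|\varphi\|-\varphi(J))$. Hence~\eqref{eq:total mass}, \eqref{eq:defect} and the Cauchy--Schwarz inequality give
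$$
\sum_u\sum_{|\sigma|=i}\E\|O_{u,\sigma}u_bV_i\|\le\frac{2U}{\sqrt\ell}=\frac{2U}{(12n)^2},
\qquad
\sum_u\sum_{|\sigma|=i}\E\|O_{u,\sigma}u_bV_i^\perp\|\le U .
$$
Let $S_\sigma$ have columns $12nV_i$ and $V_i^\perp/(12n)$. Summing over $i<n$, we get
\begin{equation}\label{eq:off diagonal}
\sum_u\sum_{|\sigma|<n}\E\tn{O_{u,\sigma}u_bS_\sigma}\le n\cdot\frac{3U}{12n}=\frac U4 .
\end{equation}

Consider next the operators $D_{u,\sigma}$ with $|\sigma|=n$. Apply~\eqref{eq:get sign} and~\eqref{eq:defect} at stage $i$, and apply~\eqref{eq:keep sign} at each later stage. This shows that for every $i<n$,
\begin{equation}\label{eq:signs}
\sum_u\sum_{|\sigma|=n}\E\,\Delta\big(\sigma_iD_{u,\sigma}u_bV_i\big)\le\frac{2U}\ell .
\end{equation}
Set $\sigma_n=-\sigma_0$. Since $V_n=-V_0$, the estimate~\eqref{eq:signs} holds for $i=n$ as well. Since $\sigma_n\ne\sigma_0$, there is $i=i(\sigma)<n$ with $\sigma_{i+1}=-\sigma_i$. For this $i$ write
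$$
z=D_{u,\sigma}u_b,\qquad\varphi=\sigma_izV_i,\qquad\varphi'=\sigma_{i+1}zV_{i+1}.
$$
Then $\varphi+\varphi'=\sigma_iz(V_i-V_{i+1})$, and therefore
$$
\|zV_i\|\le\|\varphi\|+\|\varphi'\|=\Delta(\varphi)+\Delta(\varphi')+(\varphi+\varphi')(1)\le\Delta(\varphi)+\Delta(\varphi')+\frac\pi n\tn z .
$$
Summing, and using~\eqref{eq:total mass} and~\eqref{eq:signs}, we obtain
$$
\sum_u\sum_{|\sigma|=n}\E\|D_{u,\sigma}u_bV_{i(\sigma)}\|\le\frac{2(n+1)U}\ell+\frac{\pi U}n\le\frac{5U}n .
$$
Also, by~\eqref{eq:total mass},
$$
\sum_u\sum_{|\sigma|=n}\E\|D_{u,\sigma}u_bV_{i(\sigma)}^\perp\|\le\sum_u\sum_{|\sigma|=n}\E\tn{D_{u,\sigma}u_b}\le U .
$$
Let $S_\sigma$ have columns $\sqrt nV_{i(\sigma)}$ and $V_{i(\sigma)}^\perp/\sqrt n$. Since $\sqrt n=24$,
\begin{equation}\label{eq:diagonal}
\sum_u\sum_{|\sigma|=n}\E\tn{D_{u,\sigma}u_bS_\sigma}\le\frac{6U}{\sqrt n}=\frac U4 .
\end{equation}
All the matrices $S_\sigma$ have determinant $1$ and norm at most $12n\le A$. The lemma now follows from~\eqref{eq:decomposition}, \eqref{eq:off diagonal} and~\eqref{eq:diagonal}.
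\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} when $E=\M_*$]
We prove the following by induction on $k\ge0$. For every $\tau\in\N$ and every martingale $(u_j)$ indexed by $[0,A^k\tau]$ with $\tn{u_j}\le2$, there are a subinterval $[a,b]$ of length $\tau$ and a splitting of size $A^k$ at time $a$ such that
\begin{equation}\label{eq:iterated}
\sum_i\E\tn{T_iu_bS_i}\le2^{1-k}.
\end{equation}

For $k=0$ take the single pair consisting of the two identity operators. To pass from $k$ to $k+1$, apply the inductive hypothesis with $A\tau$ in place of $\tau$. This gives an interval $[a_0,b_0]$ of length $A\tau$ and a splitting $(T_i,S_i)_i$ at time $a_0$. The processes $(T_iu_jS_i)_{j\in[a_0,b_0]}$ form a finite family of martingales. Lemma~\ref{lem:halving} provides a subinterval $[a,b]$ of length $\tau$ and splittings $(T_{i,i'},S_{i,i'})_{i'}$ for them. The pairs $(T_{i,i'}T_i,\,S_iS_{i,i'})$ form a splitting of size $A^{k+1}$ at time $a$, and they satisfy~\eqref{eq:iterated} with $k+1$ in place of $k$.

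Taking $\tau=1$ and $k\ge2$, we see that Lemma~\ref{lem:reduction} applies with $m=H=A^k$ and $\e=2^{1-k}$. Hence
$$
\LL^{s\to E}\big(C_s2^{1-k}\big)\lesssim kA^k\le(2A)^k .
$$
As $\LL^{s\to E}$ is nonincreasing, the second estimate in~\eqref{eq:main} holds with $q=\log_2(2A)<2^{15}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKL} L.~Ambrosio, B.~Kleiner and E.~Le~Donne. Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane. \emph{J. Geom. Anal.} 19, 2009.

\bibitem{Ass} P.~Assouad. Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France} 111, 1983.

\bibitem{ANT} T.~Austin, A.~Naor and R.~Tessera. Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces. \emph{Groups Geom. Dyn.} 7, 2013.

\bibitem{BJLPS} S.~Bates, W.~B.~Johnson, J.~Lindenstrauss, D.~Preiss and G.~Schechtman. Affine approximation of Lipschitz functions and nonlinear quotients. \emph{Geom. Funct. Anal.} 9, 1999.

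\bibitem{CK06} J.~Cheeger and B.~Kleiner. On the differentiability of Lipschitz maps from metric measure spaces to Banach spaces. In \emph{Inspired by S.~S.~Chern}, World Scientific, 2006.

\bibitem{CK10} J.~Cheeger and B.~Kleiner. Differentiating maps into $L^1$, and the geometry of BV functions. \emph{Ann. of Math.} 171, 2010.

\bibitem{CKN} J.~Cheeger, B.~Kleiner and A.~Naor. Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$. \emph{Acta Math.} 207, 2011.

\bibitem{EGLNN} S.~Eriksson-Bique, C.~Gartland, E.~Le~Donne, L.~Naples and S.~Nicolussi-Golo. Nilpotent groups and bi-Lipschitz embeddings into $L^1$. \emph{Int. Math. Res. Not.}, 2023.

\bibitem{FSSC} B.~Franchi, R.~Serapioni and F.~Serra~Cassano. Rectifiability and perimeter in the Heisenberg group. \emph{Math. Ann.} 321, 2001.

\bibitem{Gro} M.~Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. IH\'ES} 53, 1981.

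\bibitem{LaN} V.~Lafforgue and A.~Naor. Vertical versus horizontal Poincar\'e inequalities on the Heisenberg group. \emph{Israel J. Math.} 203, 2014.

\bibitem{LD} E.~Le~Donne. A primer on Carnot groups. \emph{Anal. Geom. Metr. Spaces} 5, 2017.

\bibitem{LeN} J.~R.~Lee and A.~Naor. $L_p$ metrics on the Heisenberg group and the Goemans--Linial conjecture. In \emph{Proc. 47th FOCS}, 2006.

\bibitem{Li} S.~Li. Coarse differentiation and quantitative nonembeddability for Carnot groups. \emph{J. Funct. Anal.} 266, 2014.

\bibitem{LiN} S.~Li and A.~Naor. Discretization and affine approximation in high dimensions. \emph{Israel J. Math.} 197, 2013.

\bibitem{NY18} A.~Naor and R.~Young. Vertical perimeter versus horizontal perimeter. \emph{Ann. of Math.} 188, 2018.

\bibitem{NY22} A.~Naor and R.~Young. Foliated corona decompositions. \emph{Acta Math.} 229, 2022.

\bibitem{Pan} P.~Pansu. M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un. \emph{Ann. of Math.} 129, 1989.

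\bibitem{Rag} M.~S.~Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Ryo} S.-Y.~Ryoo. Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces. Preprint, 2022.

\bibitem{Sem} S.~Semmes. On the nonexistence of bi-Lipschitz parameterizations and geometric problems about $A_\infty$-weights. \emph{Rev. Mat. Iberoamericana} 12, 1996.

\bibitem{Tak} M.~Takesaki. \emph{Theory of Operator Algebras I}. Springer, 1979.

\end{thebibliography}
\end{document}
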